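\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\til{\widetilde}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\newenvironment{pf}{\noindent{\it Proof:}\quad}{\hfill$\square$\vskip 12pt}

\begin{document}

\title{The Gromov norm and pseudo--Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded $3$--cocycle on the stable leaf space of a pseudo--Anosov
flow without perfect fits. Its value on the fundamental class counts the hinge
tetrahedra of the veering triangulation, and it follows that the Gromov norm of
the manifold is at least one sixth of their number.

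As a consequence, the mapping torus of a pseudo--Anosov map of a closed surface
of genus $g$ has volume at least $v_3g/24$ times the translation length of the
map in the curve graph. The order of growth in $g$ is optimal.

A second cocycle shows that removing the singular orbits multiplies the volume
by at most $4$, and that Calegari's transverse norm is at least the Gromov norm
of the complement of these orbits.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Gromov and Thurston \cite{Gr,Th}, a hyperbolic $3$--manifold $M$
has volume $v_3\|M\|$, where $\|M\|$ is the Gromov norm and $v_3=1.0149\ldots$ is
the volume of the regular ideal tetrahedron. Every fundamental cycle therefore
gives an upper bound for the volume. Lower bounds are harder to extract from
topology, and one source of them is a surface or lamination in $M$. I. Agol
\cite{Ag99} obtained one from the guts of an incompressible surface, and it was
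sharpened by Agol, Storm and Thurston \cite{AST}. D. Calegari \cite{Ca} studied
cycles through the positions of their vertices in the leaf space of a foliation
or lamination. Admitting only simplices which project into a segment of the leaf
space, he obtained a norm which majorizes $\|M\|$ and which he proposed as a
measure of branching. T. Kuessner \cite{Ku} used norms of this kind to extend
Agol's bound to tight laminations.

These results give no lower bound on volume for the stable lamination of a
pseudo--Anosov map or flow, since its guts are solid tori. In this paper we show
that the branching of its leaf space nevertheless forces the ordinary Gromov norm
to be large. We do so by writing down bounded cocycles on the leaf space.

Throughout, $M$ is an oriented $3$--manifold of one of two kinds. Either it is
closed, and is equipped with a pseudo--Anosov flow which has a singular orbit and
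no perfect fits; or it is the mapping torus of a pseudo--Anosov map of an
oriented hyperbolic surface of finite type, equipped with the suspension flow.
The complement $N$ of the singular orbits has a canonical ideal triangulation
$\tau$, the {\em veering triangulation} of Agol and Gu\'eritaud \cite{Ag11,Gu16}.
Its edges have positive or negative slope, and each tetrahedron has two
distinguished opposite edges, its diagonals. A tetrahedron is a {\em hinge} if
the slopes of its diagonals have different signs. Let $h(\tau)$ be the number of
hinges. Our main result is

\vskip 12pt
{\noindent{\bf Theorem 2.4.4.}
{\it The Gromov norm of $M$ satisfies $\|M\|\ge h(\tau)/6$.}}
\vskip 12pt

For once--punctured torus bundles, Gu\'eritaud and Futer \cite{Gu06} proved the
sharp inequality $\|M\|\ge h(\tau)$. Their proof depends on $\tau$ being
geometric, which fails for generic pseudo--Anosov maps of more complicated
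surfaces \cite{FTW}. Our proof uses no hyperbolic geometry. One consequence is
that if the edges of $\tau$ have bounded degree, then $\vol(M)$ is comparable to
the number of tetrahedra (corollary~\ref{degree}).

Now let $M_f$ be the mapping torus of a pseudo--Anosov map $f:S\to S$. J. Brock
\cite{Br} proved that $\vol(M_f)$ is comparable to the translation length of $f$
in the pants graph, with constants depending on $S$. In particular the volume is
bounded below by some multiple of the stable translation length $\ell_C(f)$ in
the curve graph. The dependence on $S$ is understood for upper bounds: Kojima and
McShane \cite{KM} (see also \cite{BB}) proved that
$\vol(M_f)\le 3\pi|\chi(S)|\log\lambda(f)$, where $\lambda(f)$ is the dilatation.
Effective lower bounds were found by Futer and Schleimer \cite{FS} and by Aougab,
Taylor and Webb \cite{ATW}. In these, as in all earlier bounds of this kind known
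to us, the constant tends to zero as $S$ becomes more complicated. We show that
it can be taken to grow linearly.

\vskip 12pt
{\noindent{\bf Theorem 3.2.3.}
{\it If $S$ is closed of genus $g\ge2$, then
$$\vol(M_f)\ge \frac{v_3}{24}\,g\,\ell_C(f).$$
For any $S$, let $S^\circ$ be the complement of the singular points of $f$, and
let $\ell_A(f)$ be the stable translation length of $f$ in the arc graph of
$S^\circ$. Then
$$\vol(M_f)\ge \frac{v_3}{6}\,|\chi(S^\circ)|\,\ell_A(f).$$}}
\vskip 6pt

No faster growth in $g$ is possible (example~\ref{sharp}).

In the last section we return to Calegari's norm. Write $\phi$ for the map from
$\til M$ to the stable leaf space, and $\|([M],\phi)\|_{FG}$ for the associated
norm of the fundamental class \cite[\S4.2]{Ca}.

\vskip 12pt
{\noindent{\bf Theorem 4.2.1.}
{\it We have $\|M\|\le\|N\|\le4\|M\|$. If $M$ is closed, then also
$\|N\|\le\|([M],\phi)\|_{FG}$.}}
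\vskip 12pt

Thus puncturing a pseudo--Anosov map at all of its singular points multiplies the
volume of the mapping torus by at most $4$, whatever the surface.

Several earlier ideas enter the proofs. The hinge cocycle is a sum of local
counting terms, like the quasimorphisms of Brooks \cite{Bk}. The use of veering
tetrahedra to bound distances in the arc graph is due to Minsky and Taylor
\cite{MT}; what we add is that it suffices to count hinges. The factor $4$ above
comes from a cohomological form of the subdivision in \cite[Theorem 4.1.3]{Ca}.
We do not claim that the numerical constants are optimal, nor that $h(\tau)$
alone bounds the volume from above.

\section{Cocycles on the leaf space}

\subsection{Flows and rectangles}

Let $\Gamma=\pi_1(M)$. If $M$ is closed, let $P$ be the orbit space of the lifted
flow on $\til M$, which is a plane \cite{FM}. If $M$ is a mapping torus, let $P$
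be the metric completion of the universal cover of the fiber in its singular flat
metric. Then $\Gamma$ acts on $P$, preserving the orientation and each of two
transverse singular foliations. We call the stable foliation {\em vertical} and
the unstable one {\em horizontal}.

Let $\Sigma\subset P$ be the set of singular points. It includes any points added
in the completion, which have infinitely many prongs. So every point of $\Sigma$
has at least three vertical prongs. No leaf contains two points of $\Sigma$, and
a horizontal leaf meets a vertical leaf at most once. The vertical leaf through
$s\in\Sigma$ divides $P$ into {\em sectors}. For a sector $X$, we write $X^+$ and
$X^-$ for the next sectors counterclockwise and clockwise. The sectors
$X^-,X,X^+$ are distinct, and two different sectors have at most one bounding
prong in common.

Let $T$ be the space of vertical leaves, and regard $\Sigma$ as a subset of $T$.
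For a mapping torus, $T$ is the $\R$--tree dual to a measured foliation. In the
closed case $T$ is Hausdorff because there are no perfect fits \cite{Fe}, and so
it is again a tree. Any $a,d\in T$ are joined by a unique arc $[a,d]$, which is a
finite concatenation of projections of horizontal segments, and there is a nearest
point projection $T\to[a,d]$. For $s\in\Sigma$, the components of $T-s$ are the
images of the sectors at $s$, and we denote them by the same letters.

Any four points of a tree can be split into two pairs spanning arcs with at most
one common point. Hence
\begin{itemize}
\item[$(*)$] among four points of $T$ there are at most four unordered pairs
$\{a,d\}$ such that the other two points have distinct projections to $[a,d]$.
\end{itemize}

\begin{defn}
A {\em rectangle} is an embedded copy of $[0,1]^2$ in $P$, with no singular point
in its interior, on which the two foliations are the coordinate foliations. It is
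{\em framed} by choosing one vertical side to be the left side; the orientation of
$P$ then determines the top and the bottom. It is {\em maximal} if it has a
singular point in the interior of each side. In a framed maximal rectangle we
call these points $l,t,b,r$, for left, top, bottom and right.

An {\em oriented edge} is a pair $e=(u,v)$ of singular points which are opposite
corners of a rectangle. This rectangle is unique, and we frame it with $u$ on the
left. The {\em sign} $\sigma(e)$ is $+1$ if $u$ is the bottom left corner and
$-1$ if it is the top left corner. Note that $\sigma(u,v)=\sigma(v,u)$.
\end{defn}

We use the following description of $\tau$, from \cite{Gu16} for mapping tori and
from \cite[\S4]{LMT} for flows. The tetrahedra of $\tau$ correspond to the
$\Gamma$--orbits of maximal rectangles. The ideal vertices of a lifted tetrahedron
are the four singular points of its rectangle, any two of which form an edge, and
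the orderings $(l,t,b,r)$ orient the tetrahedra coherently. Changing the frame
gives the ordering $(r,b,t,l)$, which differs by an even permutation. Every
oriented edge $e$ is the pair $(l,r)$ of exactly one framed maximal rectangle,
obtained by stretching the rectangle of $e$ up and down until it meets singular
points. We call the top point of this maximal rectangle the {\em apex} of $e$.

\begin{defn}
The {\em diagonals} of a tetrahedron are $(l,r)$ and $(t,b)$. The tetrahedron is
a {\em hinge} if $\sigma(l,r)\ne\sigma(t,b)$.
\end{defn}

The term is that of \cite{Gu06,FG}; hinges are also called toggles. The other four
edges always have the same signs:
\begin{equation}\label{signs}
\sigma(l,t)=\sigma(b,r)=+1,\qquad \sigma(t,r)=\sigma(l,b)=-1.
\end{equation}

\subsection{Cocycles and the Gromov norm}

The Gromov norm $\|M\|$ is the infimum of the $L_1$ norms of real singular cycles
representing the fundamental class. If $M$ has cusps, we truncate them and use
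cycles relative to the boundary.

\begin{defn}
A {\em cocycle on $T$} is an alternating $\Gamma$--invariant function
$c:T^4\to\R$ such that
$\sum_{k=0}^4(-1)^kc(p_0,\dots,\widehat{p_k},\dots,p_4)=0$ for all
$p_0,\dots,p_4\in T$. We write $\|c\|$ for the supremum of $|c|$, and $c(\tau)$
for the sum of $c(l,t,b,r)$ over the tetrahedra of $\tau$.
\end{defn}

Call a map $\psi:\til M\to T$ {\em admissible} if it is equivariant and sends each
boundary plane to the corresponding point of $\Sigma$. It need not be continuous.
Evaluating $c$ on the images of the vertices of a lifted simplex defines a
singular cocycle $\psi^*c$ on $M$, which vanishes on simplices in $\partial M$.

\begin{lem}\label{pairing}
For a suitable orientation of $M$, we have $\langle\psi^*c,[M]\rangle=c(\tau)$
for every admissible $\psi$. In particular, if $c$ is bounded then
$|c(\tau)|\le\|c\|\cdot\|M\|$.
\end{lem}
\begin{pf}
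By the usual prism formula, two admissible maps give cohomologous relative
cocycles. So it suffices to compute with one of them.

Decompose $M$ into the truncated tetrahedra of $\tau$ and solid tori about the
singular orbits, and choose a triangulation which subdivides this decomposition.
Let $\psi$ send each lifted solid torus or boundary plane to its point of
$\Sigma$, and each remaining point of $\til M$ to a vertex of the smallest lifted
simplex of $\tau$ which contains it. Since $\Gamma$ acts freely on $\til M$, this
can be done equivariantly. Simplices in the solid tori contribute zero. By the
oriented form of Sperner's lemma, the simplices in a truncated tetrahedron
contribute a total of $c(l,t,b,r)$.
\end{pf}

\subsection{Arches}

\begin{lem}\label{rectangle}
Two distinct horizontal segments with no interior singular points, which project
onto the same arc of $T$, are the horizontal sides of a rectangle.
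\end{lem}
\begin{pf}
Over an interior point of the arc, the two segments cross either the same
nonsingular leaf, or the same singular leaf from a sector $X$ to a sector $Y$. In
the second case they cross the same prong, since $X$ and $Y$ share only one. So the
vertical segment joining them contains no singular point, and has a product
neighborhood. Over an endpoint of the arc, the vertical segment joining them lies
in a nonsingular leaf or in the boundary of the sector containing the rest of the
arc, and has a product neighborhood on that side. These neighborhoods fit together
to give the rectangle.
\end{pf}

Say that an oriented arc of $T$ {\em passes under} an interior point $s\in\Sigma$
if it arrives through a sector $X$ and leaves through $X^+$. A horizontal segment
which follows the arc from left to right then crosses the leaf of $s$ below $s$.
Since $X^+\ne X^-$, an arc and its reverse never pass under the same point. In a
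framed maximal rectangle, $[l,r]$ passes under $t$ and $[r,l]$ passes under $b$.

\begin{defn}
Let $e=(u,v)$ be an oriented edge, let $X$ be the sector at $u$ containing $v$,
and let $Y$ be the sector at $v$ containing $u$. Define disjoint subsets of $T$ by
$$L_e=\{u\}\cup X^-,\qquad R_e=\{v\}\cup Y^+.$$
We call $e$ an {\em arch} of the oriented arc $[a,d]$ if $a\in L_e$ and
$d\in R_e$. Equivalently, $a\le u<v\le d$ in the order of the arc, and the arc
passes under whichever of $u,v$ lie in its interior. The {\em span} of $e$ is
$[u,v]$.
\end{defn}

If $(u,v)$ is an arch with apex $t$, then the arc passes under $t$. Hence $(u,t)$
and $(t,v)$ are arches too.

\begin{lem}\label{nested}
Suppose the spans of two distinct arches of $[a,d]$ have a common interior point.
Then one of the arches, say $(u,v)$ with apex $t$, has the property that the span
of the other lies in $[u,t]$ or in $[t,v]$.
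\end{lem}
\begin{pf}
We first show that arches do not cross. Suppose $(u,v)$ and $(u',v')$ are arches
with $u<u'<v<v'$. Let $\alpha$ be the horizontal side of the rectangle of $(u,v)$
which ends at $v$, and let $\alpha'$ be the horizontal side of the rectangle of
$(u',v')$ which starts at $u'$. They lie in different leaves, so by
lemma~\ref{rectangle} their parts over $[u',v]$ are the horizontal sides of a
rectangle. Frame it with $u'$ on the left. Since the arc passes under $u'$, the
side in $\alpha$ is the bottom. Since the arc passes under $v$, the side in
$\alpha'$ is the bottom. This is a contradiction.

So one of the two given spans contains the other; say
$[u',v']\subsetneq[u,v]$. Suppose $u'<t<v'$. If $u'\ne u$ then $(u',v')$ crosses
the arch $(u,t)$, and if $v'\ne v$ then it crosses the arch $(t,v)$. Neither is
possible.
\end{pf}

\subsection{The hinge cocycle}

Each oriented edge divides $T$ into four parts, apart from a small ambiguity at
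the apex. We send these parts to the vertices of a simplex and pull back its volume.

\begin{defn}
Let $\eps_0,\dots,\eps_3$ be the standard basis of $\R^4$, and put
$\mu=(\eps_1+\eps_2)/2$. Let $e=(u,v)$ be an oriented edge with apex $t$. Define
$\kappa_e:T\to\R^4$ to be $\eps_0$ on $L_e$ and $\eps_3$ on $R_e$. At any other
point, let $\kappa_e$ be $\eps_1$, $\mu$ or $\eps_2$ according as the projection of
the point to $[u,v]$ comes before $t$, equals $t$, or comes after $t$. Put
$$c_e(p_0,\dots,p_3)=\det\bigl(\kappa_e(p_0),\dots,\kappa_e(p_3)\bigr),
\qquad c=\sum_e\sigma(e)\,c_e,$$
where the sum is over all oriented edges in $P$.
\end{defn}

\begin{lem}\label{bounded}
On each quadruple only finitely many $c_e$ are nonzero. The function $c$ is a
cocycle on $T$, and $\|c\|\le12$.
\end{lem}
\begin{pf}
Fix a quadruple, and suppose $c_e$ is nonzero on it. Then exactly one of its
points, say $a$, lies in $L_e$, and exactly one, say $d$, lies in $R_e$. So $e$ is
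an arch of $[a,d]$; we say that it {\em belongs} to the ordered pair $(a,d)$. The
other two points lie outside $L_e\cup R_e$, so their projections $p,q$ to $[a,d]$
lie in the span of $e$. They have different values of $\kappa_e$, so $p\ne q$ and
one of the following holds:
\begin{enumerate}
\item[(i)] the apex of $e$ lies strictly between $p$ and $q$, and $|c_e|=1$;
\item[(ii)] the apex of $e$ is $p$ or $q$, and $|c_e|=1/2$.
\end{enumerate}
By lemma~\ref{nested}, at most one edge of type (i) belongs to $(a,d)$, and likewise
at most one belongs to $(d,a)$. By the same lemma, distinct arches of an oriented
arc have distinct apexes. Moreover, a point cannot be the apex both of an arch of
$[a,d]$ and of an arch of $[d,a]$, since both arcs would pass under it. So at most
two edges of type (ii) belong to $(a,d)$ or $(d,a)$.

Each unordered pair $\{a,d\}$ thus accounts for at most four edges, and for at most
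$3$ in the sum $\sum_e|c_e|$. By $(*)$, at most four pairs occur. This proves
finiteness and the bound.

All values of $\kappa_e$ have coordinate sum $1$. So if we add a row of ones to the
matrix with columns $\kappa_e(p_0),\dots,\kappa_e(p_4)$, the determinant vanishes.
Expanding along this row gives the cocycle identity for $c_e$, and hence for $c$.
Each $c_e$ is alternating. Finally, $c$ is $\Gamma$--invariant because its
definition uses only the two foliations and the orientation of $P$.
\end{pf}

\begin{lem}\label{value}
For a framed maximal rectangle, $c(l,t,b,r)=2$ if the tetrahedron is a hinge, and
$c(l,t,b,r)=0$ otherwise.
\end{lem}
\begin{pf}
All four points lie on $[l,r]$, and so does the span of any edge which contributes.
We first sum over the edges directed from left to right.

Suppose that $l<t<b<r$, so that $\sigma(t,b)=-1$. The pairs $(l,t)$ and $(b,r)$
contribute nothing, since in each case the other two points have the same
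projection. So a contributing edge $e=(u,v)$ belongs to one of $(l,r)$, $(l,b)$,
$(t,r)$, $(t,b)$, and its span contains $t$ and $b$. If $u=t$, then both $l$ and $t$
lie in $L_e$, because $[l,r]$ passes under $t$; this makes $c_e$ zero. Therefore $t$
is interior to the span, and $e$ is an arch of $[l,r]$ or of $[l,b]$.

The edges $(l,r)$ and $(l,b)$ are arches of these two arcs respectively, and both
have apex $t$. By lemma~\ref{nested}, $e$ is one of them. Since $[l,r]$ does not
pass under $b$, we have $r\notin R_{(l,b)}$. Hence
\begin{align*}
c_{(l,r)}(l,t,b,r)&=\det(\eps_0,\mu,\eps_2,\eps_3)=\tfrac12,\\
c_{(l,b)}(l,t,b,r)&=\det(\eps_0,\mu,\eps_3,\eps_2)=-\tfrac12.
\end{align*}
By (\ref{signs}) the total is $(1+\sigma(l,r))/2$.

Suppose instead that $l<b<t<r$, so that $\sigma(t,b)=+1$. By the mirror image of
this argument, the contributing edges are $(l,r)$ and $(b,r)$, and
\begin{align*}
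c_{(l,r)}(l,t,b,r)&=\det(\eps_0,\mu,\eps_1,\eps_3)=-\tfrac12,\\
c_{(b,r)}(l,t,b,r)&=\det(\eps_1,\mu,\eps_0,\eps_3)=\tfrac12.
\end{align*}
The total is $(1-\sigma(l,r))/2$.

In both cases the total is $1$ for a hinge and $0$ otherwise. The edges directed
from right to left are handled by the same computation in the other frame. Since
$(r,b,t,l)$ is an even permutation of $(l,t,b,r)$, they contribute the same amount.
\end{pf}

\begin{thm}\label{main}
The Gromov norm of $M$ satisfies $\|M\|\ge h(\tau)/6$.
\end{thm}
\begin{pf}
By lemmas~\ref{value}, \ref{pairing} and \ref{bounded}, we have
$2h(\tau)=c(\tau)\le12\|M\|$.
\end{pf}

\begin{rmk}
It is essential that every point of $\Sigma$ have at least three prongs. If we mark
a closed orbit of the suspension of an Anosov map of the torus, its complement has
a veering triangulation with hinges, but the closed manifold has Gromov norm zero.
Here $T$ is a line, and lemma~\ref{rectangle} fails.
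\end{rmk}

\section{Counting hinges}

\subsection{The size of a veering triangulation}

By (\ref{signs}), each face of a tetrahedron has two edges of one sign and one of
the other. Call the latter the {\em odd} edge of the face. It is the non--diagonal
edge whose sign is opposite to that of the diagonal in the face. So in a
tetrahedron which is not a hinge, two edges are odd in both of their faces and the
rest are odd in neither. In a hinge, each of the four non--diagonal edges is odd
in exactly one of its faces.

\begin{cor}\label{degree}
If $\tau$ has $|\tau|$ tetrahedra and every edge has degree at most $d$, then
$$\frac{|\tau|}{6(d-3)}\le\|M\|\le|\tau|.$$
\end{cor}
\begin{pf}
The upper bound is the standard estimate $\|M\|\le\|N\|\le|\tau|$ of \cite{Th}.
For the lower bound, go around each edge and consider the maximal runs of
consecutive faces in which it is odd. Every edge occurs twice as a diagonal, so no
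run closes up, and each run has two ends, at hinges. Each hinge supplies four
ends, so there are $2h(\tau)$ runs. A run passes through non--hinge tetrahedra at
most $d-4$ times, and each such tetrahedron is passed through exactly twice. Hence
$|\tau|-h(\tau)\le(d-4)h(\tau)$. Now apply theorem~\ref{main}.
\end{pf}

\begin{cor}
Every veering triangulation $\tau$ of an oriented cusped hyperbolic
$3$--manifold $N$ satisfies $\vol(N)\ge v_3h(\tau)/6$.
\end{cor}
\begin{pf}
After passing to a double cover we may assume that the taut structure is
transverse. Fill every cusp along a slope meeting the degeneracy locus at least
three times. By work of Schleimer--Segerman and Agol--Tsang, the result $M$ carries
a pseudo--Anosov flow without perfect fits, whose singular orbits are the cores and
whose veering triangulation is $\tau$; see \cite{AgT,SS,Ts}. Since $\|M\|\le\|N\|$,
theorem~\ref{main} applies.
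\end{pf}

\subsection{Translation length}

Let $M=M_f$. We denote by $\ell_C(f)$ the limit of $d(\alpha,f^n\alpha)/n$ in the
curve graph of $S$, and by $\ell_A(f)$ the corresponding limit in the arc graph of
$S^\circ$. In both graphs, adjacency means disjointness.

The triangulation $\tau$ is layered \cite{Ag11,Gu16}. That is, there is a sequence
$\T_i$, $i\in\Z$, of ideal triangulations of $S^\circ$, each obtained from the last
by a flip which replaces one diagonal of a tetrahedron by the other. After
replacing $f$ by its inverse if necessary, $\T_{i+|\tau|}=f(\T_i)$, and each
tetrahedron is used once in a period.

In each triangle of $\T_i$, place a mark on the side of the odd edge which faces
the triangle. There are $2|\chi(S^\circ)|$ marks. By the description of odd edges
above, a marked edge is never flipped, a flip which is not a hinge leaves the marks
unchanged, and a hinge erases two marks and creates two others. In particular
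$h(\tau)>0$, since otherwise $f$ would permute the marked edges.

A {\em $k$--block} is a sequence of consecutive flips which contains exactly $k$
hinges and ends with one of them.

\begin{lem}\label{block}
Suppose a $k$--block leads from $\T_i$ to $\T_j$.
\begin{enumerate}
\item If $k=|\chi(S^\circ)|$, then $\T_i$ and $\T_j$ have a common edge.
\item If $S$ is closed of genus $g$ and $k=g$, then some essential simple closed
curve in $S$ is a union of common edges of $\T_i$ and $\T_j$.
\end{enumerate}
\end{lem}
\begin{pf}
At most $2k-2$ of the marks of $\T_i$ are erased before the last flip. An edge
which keeps a mark until then is not flipped, and so belongs to $\T_j$. This proves
the first statement.

For the second, let $G\subset S$ consist of all the vertices and the marked edges
of $\T_i$. Each triangle has at most two sides not in $G$, so every component of
$S-G$ is a disk or an annulus. Let $G'$ be obtained from $G$ by deleting the edges
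not in $\T_j$, of which there are at most $2g-2$. A component of $S-G'$ is
obtained by gluing disks and annuli along at most $2g-2$ open arcs. Its Euler
characteristic is therefore at least $2-2g$, and its first Betti number is at most
$2g-1$.

If every embedded cycle in $G'$ were inessential, then $G'$ would lie in a disjoint
union of disks. Some component of $S-G'$ would then carry all of $H_1(S)$, which
has rank $2g$. So $G'$ contains an essential embedded cycle.
\end{pf}

\begin{lem}\label{diameter}
If $S$ is closed of genus $g\ge2$, any two essential simple closed curves
$\alpha,\beta$ in the $1$--skeleton of $\T_i$ are at distance at most $4$ in the
curve graph.
\end{lem}
\begin{pf}
By an Euler characteristic count, a pair of curves which fills $S$ has at least
$2g-1$ intersections. So curves with intersection number at most $2g-2$ are at
distance at most $2$.

There are at most $4g-4$ singular points, and $\alpha,\beta$ can be perturbed to
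cross at most once for each common vertex. So in minimal position they cross
$n\le4g-4$ times, and we may assume $n\ge2$. We apply Hempel's surgery \cite{He}.
Take an arc of $\beta$ between consecutive crossings. Its endpoints divide $\alpha$
into two arcs, one of which has at most $(n-2)/2$ crossings in its interior. This arc
and the arc of $\beta$ form a simple closed curve $\gamma$, which is essential by
minimal position. After a perturbation, $\gamma$ meets $\alpha$ at most once and
meets $\beta$ at most $n/2\le2g-2$ times. So it is within distance $2$ of both.
\end{pf}

\begin{thm}\label{translation}
If $S$ is closed of genus $g\ge2$, then
$$\vol(M_f)\ge \frac{v_3}{24}\,g\,\ell_C(f).$$
For any $S$,
$$\vol(M_f)\ge \frac{v_3}{6}\,|\chi(S^\circ)|\,\ell_A(f).$$
\end{thm}
\begin{pf}
Put $h=h(\tau)$, and divide the sequence of flips into consecutive $k$--blocks.
The map $f^k$ carries the $j$th block to the $(j+h)$th.

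In the closed case take $k=g$. For the $j$th block choose a curve $\alpha_j$ as in
lemma~\ref{block}, in such a way that $\alpha_{j+h}=f^g(\alpha_j)$. The curves
$\alpha_j$ and $\alpha_{j+1}$ lie in the $1$--skeleton of a common triangulation,
so lemma~\ref{diameter} gives
$$g\,\ell_C(f)\le d(\alpha_0,f^g\alpha_0)\le4h.$$
For the arc graph take $k=|\chi(S^\circ)|$, and choose a common edge for each block.
Consecutive choices are disjoint or equal, so $|\chi(S^\circ)|\,\ell_A(f)\le h$.
Finally, $h\le6\vol(M_f)/v_3$ by theorem~\ref{main}.
\end{pf}

\begin{exa}\label{sharp}
The closed surface of genus $g$ is filled by two curves $\alpha,\beta$ with at most
$2g$ intersections \cite{AH}. Let $f=D_\alpha^nD_\beta^{-n}$ be a product of powers
of Dehn twists. For large $n$ it is pseudo--Anosov with $\ell_C(f)\ge1$, by the
bounded geodesic image theorem \cite{MM}; see \cite{AoT}. On the other hand, $M_f$ is
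a Dehn filling of the complement in $S\times S^1$ of copies of $\alpha$ and $\beta$
at different levels. The cell structure which $\alpha\cup\beta$ induces on $S$
gives a triangulation of the exterior of this link with $O(g)$ tetrahedra. So
$\vol(M_f)\le Cg\,\ell_C(f)$ for a constant $C$ independent of $g$.
\end{exa}

\section{Transverse cocycles}

\subsection{Extension to the whole tree}

Call a tuple of points of $T$ {\em collinear} if it lies in an arc. For closed $M$,
Calegari's norm $\|([M],\phi)\|_{FG}$ is the infimum of the $L_1$ norms of those
fundamental cycles whose lifted simplices are each mapped by $\phi$ into an arc. The
following is the dual notion.

\begin{defn}
A {\em transverse cocycle} is an alternating $\Gamma$--invariant function on
collinear quadruples which satisfies the cocycle identity on collinear quintuples.
\end{defn}

\begin{lem}\label{extension}
A bounded transverse cocycle $\omega$ extends to a cocycle $\Omega$ on $T$ with
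$\|\Omega\|\le4\|\omega\|$.
\end{lem}
\begin{pf}
Write $\pi_{ij}$ for the projection to $[p_i,p_j]$, and define
$$\Omega(p_0,\dots,p_3)=\sum_{i<j}\omega(\pi_{ij}p_0,\dots,\pi_{ij}p_3).$$
This is alternating and invariant, and by $(*)$ at most four terms are nonzero. On
a collinear quadruple only the outermost pair can contribute, so $\Omega$ extends
$\omega$.

Given $p_0,\dots,p_4$, let $w^{ij}_k$ be $(-1)^k$ times the value of $\omega$ on
$(\pi_{ij}p_0,\dots,\pi_{ij}p_4)$ with the $k$th entry omitted. Since
$\sum_kw_k^{ij}=0$ for each pair $\{i,j\}$, the coboundary of $\Omega$ is
$$\sum_{i<j}\ \sum_{k\ne i,j}w_k^{ij}=-\sum_j\sum_{i\ne j}w_i^{ij}.$$
Fix $j$, and suppose $w_i^{ij}\ne0$. Then the three points other than $p_i,p_j$
project to distinct points of $[p_i,p_j]$, all different from $p_j$. Let $p_{i'}$ be
the one whose projection $m$ is nearest to $p_i$. The arcs $[p_i,p_j]$ and
$[p_{i'},p_j]$ meet in $[m,p_j]$. So $\pi_{i'j}p_i=m$, and the remaining points have
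the same projections to both arcs. It follows that $(i')'=i$. The terms $w_i^{ij}$
and $w_{i'}^{i'j}$ are obtained from one quintuple, with $m$ in positions $i$ and
$i'$, by omitting one or the other copy of $m$. Since $\omega$ is alternating, they
cancel. Thus the nonzero terms cancel in pairs.
\end{pf}

\subsection{Removing the singular orbits}

\begin{thm}\label{drilling}
We have $\|M\|\le\|N\|\le4\|M\|$. If $M$ is closed, then also
$\|N\|\le\|([M],\phi)\|_{FG}$.
\end{thm}
\begin{pf}
The first inequality holds for any Dehn filling \cite{Th}. For the others, we turn
the volume form of $N$ into a transverse cocycle. Recall that $N$ is hyperbolic,
since $\tau$ admits a strict angle structure \cite{HRST}.

Let $\widehat P$ be the universal cover of $P-\Sigma$, with a singular point added
for each lift of a punctured neighborhood of a point of $\Sigma$. The group
$\pi_1(N)$ acts on $\widehat P$. The stabilizer of a singular vertical leaf is a
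peripheral subgroup, and that of any other vertical leaf is trivial or cyclic. So
we can choose an equivariant map $\xi$ from the set of vertical leaves of
$\widehat P$ to the sphere at infinity of $\til N=\mathbb H^3$. It sends each
singular leaf to its parabolic fixed point.

Next we lift arcs. Express an arc of $T$ as a finite concatenation of projections of
horizontal segments without interior singular points, and lift the segments to
$\widehat P$ in turn. At a junction on a nonsingular leaf there is just one way to
continue from the lifted leaf. At a junction at $s\in\Sigma$, the sectors at the
lift of $s$ are indexed by $\Z$. Among the lifts of the outgoing sector, take the one
nearest to the lifted incoming sector. If two are equally near, choose between them
by an independent toss of a fair coin.

Since $s$ has at least three prongs, this rule lifts adjacent sectors to sectors
adjacent along a lift of their common prong, with no tie. So subdividing a segment
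does not affect the result. By lemma~\ref{rectangle}, neither does replacing a
segment by another with the same projection. We obtain a random lift
$p\mapsto\widehat p$ of the arc to the vertical leaves of $\widehat P$, with finitely
many outcomes up to covering transformations. Its distribution depends only on the
arc, and is compatible with reversal, with passing to subarcs, and with the action
of $\Gamma$.

For a collinear quadruple, lift an arc containing it, and let
$\omega(p_0,\dots,p_3)$ be the expected signed volume of the ideal tetrahedron with
vertices $\xi(\widehat p_0),\dots,\xi(\widehat p_3)$. A collinear quintuple can be
lifted all at once, so $\omega$ is a transverse cocycle, and $\|\omega\|\le v_3$.

The arc $[l,r]$ of a maximal rectangle is lifted by lifting the rectangle. Hence
$\omega(l,t,b,r)$ is the signed volume of the corresponding straightened tetrahedron
of $\tau$. With the appropriate orientation these volumes sum to $\vol(N)$, whether
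or not $\tau$ is geometric; see \cite{NY}. So the extension $\Omega$ of
lemma~\ref{extension} has $\Omega(\tau)=v_3\|N\|$ and $\|\Omega\|\le4v_3$, and
lemma~\ref{pairing} gives $\|N\|\le4\|M\|$.

If $M$ is closed, then $\phi$ is admissible. On a simplex which $\phi$ maps into an
arc, $|\phi^*\Omega|\le v_3$. By lemma~\ref{pairing}, a fundamental cycle made of
such simplices has $L_1$ norm at least $\|N\|$.
\end{pf}

\begin{cor}
The flow has at most $4\|M\|$ singular orbits.
\end{cor}
\begin{pf}
Each singular orbit gives a cusp of $N$, and by a theorem of Adams \cite{Ad} a
hyperbolic $3$--manifold with $n$ cusps has volume at least $nv_3$.
\end{pf}

\end{document}
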